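\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp Fourier decay of fractal measures]{Sharp Fourier decay of fractal measures on the paraboloid in $\R^3$, and Schr\"odinger divergence sets in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mean square of the Fourier transform of an $\alpha$-dimensional measure over a positively curved hypersurface in $\R^d$, $d\ge3$, has decay exponent at least $(\alpha+d-1)/3$ for $\frac{d-1}2<\alpha\le\frac{d+1}2$. This determines the decay exponent of the paraboloid in $\R^3$ for every $\alpha$. It also improves Mattila's 1987 bound for spherical averages in every dimension $d\geq3$. As a consequence, the divergence sets of the planar Schr\"odinger equation with $H^s$ data have dimension at most $4-6s$ for $1/3<s<1/2$, which is sharp.
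\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\R^d$ be a compact smooth hypersurface, possibly with boundary, with definite second fundamental form. The main examples are the sphere and the truncated paraboloid $\mathbb P^{d-1}$. For a positive measure $\mu$ on the unit ball, put $c_\alpha(\mu)=\sup_{z,r}r^{-\alpha}\mu(B(z,r))$. Let $\beta_d(\alpha,S)$ be the supremum of the $\beta$ for which
\[
\int_S|\widehat\mu(R\omega)|^2\,d\omega\lesssim c_\alpha(\mu)\,\|\mu\|\,R^{-\beta}\qquad\text{for all $\mu$ and all }R\ge1 .
\]
Mattila's problem is to find this exponent. In the plane it was solved by Mattila \cite{Ma} and Wolff \cite{W99}, and Erdo\u gan and Oberlin \cite{EO} extended Wolff's theorem to other families of curves. For $d\geq3$, after work including \cite{Er,LR}, the best bounds known to us were
\begin{equation}\label{known}
\beta_d(\alpha,S)\ge
\begin{cases}
\alpha,&0<\alpha\le\frac{d-1}2\quad\text{(Mattila \cite{Ma})},\\
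\frac{d-1}2,&\frac{d-1}2\le\alpha\le\frac d2\quad\text{(Mattila \cite{Ma})},\\
\frac{(d-1)\alpha}d,&\frac d2\le\alpha\le d\quad\text{(\cite{DG} for $d=3$; Du--Zhang \cite{DZ})}.
\end{cases}
\end{equation}
The first line is sharp. Du \cite[Theorem 1.2]{Du} showed that the last line is sharp for the paraboloid when $\alpha\ge d-1$, and that $\beta_3(\alpha,\mathbb P^2)\le(\alpha+2)/3$ for $1<\alpha\le2$.

Our main result is the following estimate for $E_Sf(z)=\int_Se^{iz\cdot\omega}f(\omega)\,d\omega$.

\begin{theorem}\label{main}
Let $d\ge3$ and $\frac{d-1}2<\alpha\le\frac{d+1}2$. Let $R\ge1$, and let $\mu$ be a positive measure on $B(0,R)$ with $\mu(B(z,r))\le r^\alpha$ for all $z$ and all $r\ge1$. Then for every $\eps>0$,
\[
\int|E_Sf|^2\,d\mu\le C_{S,\alpha,\eps}\,R^{\frac{2\alpha-d+1}3+\eps}\,\|f\|_{L^2(S)}^2 .
\]
\end{theorem}

\begin{corollary}\label{decay}
In this range, $\beta_d(\alpha,S)\ge(\alpha+d-1)/3$. In particular,
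\[
\beta_3(\alpha,\mathbb P^2)=
\begin{cases}
\alpha,&0<\alpha\le1,\\
(\alpha+2)/3,&1\le\alpha\le2,\\
2\alpha/3,&2\le\alpha\le3.
\end{cases}
\]
\end{corollary}

For every $S$, including the sphere, this improves \eqref{known} throughout $\frac{d-1}2<\alpha<\frac{d(d-1)}{2d-3}$. Thus the constant stretch in Mattila's bound, which is sharp in the plane, is not sharp in any higher dimension. We do not claim that the new bound is sharp for spheres, or for $d\ge4$.

The second application is to the fractal form of Carleson's convergence problem, posed in \cite{SS,BBCR}. For $f\in H^s(\R^n)$, define $e^{it\Delta}f(x)$, including at $t=0$, as the limit of the Fourier integrals over $[-2^k,2^k]^n$. Let $\mathfrak a_n(s)$ be the supremum over $f\in H^s$ of the Hausdorff dimension of the set where $\lim_{t\downarrow0}e^{it\Delta}f(x)=f(x)$ fails. It is known that $\mathfrak a_n(s)=n-2s$ for $n/4\le s\le n/2$ \cite{BBCR}. In the plane the open range was $1/3<s<1/2$, where
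\[
4-6s\le\mathfrak a_2(s)\le3-3s .
\]
The lower bound in this full range is due to Luc\`a and Ponce-Vanegas \cite[Theorem 1]{LP}, and the upper bound to Du and Zhang \cite{DZ}.

\begin{corollary}\label{div}
For $n\ge2$ and $\frac n4-\frac16<s<\frac n4$ we have $\mathfrak a_n(s)\le2n-6s$. In particular,
\[
\mathfrak a_2(s)=4-6s\qquad\text{for }1/3<s<1/2 .
\]
\end{corollary}

\subsection*{The method}
Write $d=n+1$ and $\delta=R^{-1/2}$, and suppose that the best constant in Theorem \ref{main} is about $R^\kappa$. Mattila's argument gives $\kappa\le\alpha-n/2$. In an extremal example, each wave packet must meet the measure in a set of times of dimension at least $\kappa$. A Szemer\'edi--Trotter bound would then gain a factor $\delta^\kappa$. This would give $\kappa\le\alpha-n/2-\kappa/2$, which is the theorem.

That incidence bound fails when the tubes fill out planes. In that case, however, decoupling for the parabola gains the same factor. The main difficulty is that planar and nonplanar behaviour can alternate across scales. Theorem \ref{inc} shows that a single scale always suffices: the Szemer\'edi--Trotter gain holds above it, and the remaining directions lie on a line. Section \ref{waves} turns a wave into a combinatorial object to which this theorem applies.

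The two deep inputs are the planar Furstenberg estimate of Ren and Wang \cite{RW} and decoupling for the parabola \cite{BD}. The idea of combining them is due to Wang and Wu \cite{WW}; see \cite{Wu} for weighted estimates in the plane. Section \ref{waves} is modelled on the iterations in \cite{BG,DZ}. In Section \ref{incsec}, Step 4 contains a version of the radial projection bootstrap of Orponen, Shmerkin and Wang \cite{OSW}, and Step 5 is a form of Wolff's hairbrush argument \cite{W95}. We do not use the recently announced proofs of the Falconer and three-dimensional restriction conjectures \cite{OA}.

\section{Coarse dimension}\label{coarse}

To avoid repeated pigeonholing, we count with Hrushovski's coarse dimension \cite{Hr}. It obeys the rules of Shannon entropy, and we use the same notation.

\subsection*{Definitions}
Let $\delta_J\to0$. Take a nonprincipal ultraproduct of the structures $(\R,+,\cdot,<,\Z,\delta_J,\dots)$, where the dots stand for finitely many further functions and relations. It contains an infinitesimal $\delta$. It is \emph{saturated}: countably many definable conditions can be satisfied simultaneously if every finite subfamily can. Since $\Z$ is in the language, finite definable sets of rational tuples have cardinalities that depend definably on the parameters.

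Exponents are always standard reals. Let $\lg X\in[-\infty,\infty]$ be the standard part of $\log X/\log(1/\delta)$. Write $w=O^*(X)$ if $\lg(|w|/X)\le0$, and $X\approx Y$ if $\lg X=\lg Y$. Call $w$ \emph{moderate} if $w=O^*(1)$.

The letters $A,B$ denote countable sets of parameters, and juxtaposition denotes union. For a tuple $a$ of nonstandard rationals, put
\[
H(a|A)=\inf\{\lg|X|: a\in X,\ X\text{ is definable over }A\}.
\]
Call $a$ a \emph{variable} if $H(a)<\infty$. A \emph{copy of $a$ over $A$} is a tuple satisfying the same formulas over $A$. Put $I(a;B|A)=H(a|A)-H(a|AB)$. Variables have the following properties.

\begin{enumerate}
\item[(P1)] $H(a|A)$ decreases as $A$ grows, and is continuous under increasing unions.
\item[(P2)] If $H(a|Ab)<c$, then $(a,b)$ lies in an $A$-definable set all of whose fibres over the second coordinate have size at most $\delta^{-c}$.
\item[(P3)] $H(ab|A)=H(b|A)+H(a|Ab)$.
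\item[(P4)] For any $B$, there is a copy $a'$ of $a$ over $A$ with $I(a';B|A)=0$. A nonempty $A$-definable set $X$ of variables contains a \emph{generic} point $a$, meaning that $H(a|A)=\lg|X|$.
\end{enumerate}

Here (P1) is immediate, and (P2) follows by deleting the large fibres. The inequality $\le$ in (P3) follows from (P2). For $\ge$, note that a set $X\ni(a,b)$ has at most $\delta^c|X|$ fibres larger than $\delta^{-c}$, and that the fibre over $b$ is one of them if $c<H(a|Ab)$. Property (P4) follows from saturation, since finitely many sets of smaller exponent cannot cover a set of larger exponent.

We say that $a$ \emph{determines} $b$ over $A$ if $H(b|Aa)=0$. By (P1) and (P3), mutual information of variables is symmetric and nonnegative, and satisfies the chain rule and the data processing inequality. We will also use:
\begin{enumerate}
\item[(P5)] If $I(a;B|A)=0$, then $H(u|ABw)=H(u|Aw)$ for all $u,w$ determined by $a$ over $A$. Any finite tuple $c$ has a copy $c'$ over $A$ with $I(a;c'|A)=0$.
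\end{enumerate}
The first assertion follows from the chain rule, and the second from (P4) and saturation. An \emph{independent copy of $a$ over $A$} is a copy $a'$ with $I(a';a|A)=0$.

For a moderate vector $w$ and $0\le v\le1$, let $w_v$ be $w$ rounded down to the dyadic grid whose mesh lies in $(\delta^v/2,\delta^v]$. The mesh has only logarithmically many possible values, so it has $H=0$. All entropies involving $w_v$ are Lipschitz in $v$. In particular they are determined by their values at rational $v$, and are preserved on passing to copies.

We say that $w$ is \emph{$s$-spread over $A$ up to $h$} if
\[
H(w_v|A)\ge sv\qquad(0\le v\le h).
\]
If $H(w_v|A)>0$ for all $v>0$, then $w$ and an independent copy $w'$ satisfy $|w-w'|\approx1$, since otherwise $w'$ would determine some $w_v$.

\subsection*{Basic lemmas}

\begin{lemma}\label{pair}
Let $a'$ be an independent copy of $a$ over $Ab$. If $aa'$ determines $b$ over $A$, then $2I(a;b|A)\ge H(b|A)$.
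\end{lemma}

\begin{proof}
Over $A$ we have $H(b)+2H(a|b)=H(aa'b)=H(aa')\le2H(a)$.
\end{proof}

A \emph{generic vector} in $\R^k$ is a generic point of $\delta\Z^k\cap[0,1]^k$. The next lemma is a form of Marstrand's projection theorem.

\begin{lemma}\label{mar}
Let $w\in\R^k$ be moderate, let $h\le1$, and let $e$ be generic over $Aw_h$. Then
\[
H((e\cdot w)_h|Ae)\ge\min_{0\le v\le h}\big(H(w_v|A)+h-v\big).
\]
In particular, if $w$ is $s$-spread over $A$ up to $h$, with $s\le1$, then so is $e\cdot w$ over $Ae$.
\end{lemma}

\begin{proof}
Work over $A$, and assume $w=w_h$. Let $c=(e\cdot w)_h$, and let $w'$ be an independent copy of $w$ over $ec$. Then $H(eww')=k+2H(w)-H(c|e)$.

Put $v=\min(h,-\lg|w-w'|)$. Then $w$ determines $w'_v$. Also $e\cdot(w-w')=O^*(\delta^h)$, so $w,w'$ confine $e$ to a slab of width $O^*(\delta^{h-v})$. Hence $H(eww')\le2H(w)-H(w_v)+k-(h-v)$.
\end{proof}

A family of dyadic $\rho$-cubes is a $(\rho,s,C)$-set if each ball of radius $r\geq\rho$ meets at most a fraction $Cr^s$ of them. A dyadic $\rho$-tube is the union of the lines $x=y+t\xi$ with $(\xi,y)$ in a dyadic $\rho$-square of $[-1,1]\times\R$.

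\begin{theorem}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{RW}
Let $0<s\le1$, $0<r\le2$ and $\eps>0$. There is $\eta>0$ such that the following holds for small dyadic $\rho$. Let $\mathcal P$ be a $(\rho,r,\rho^{-\eta})$-set of squares in $[0,1)^2$. Suppose that each square meets a family of $\sim M$ dyadic $\rho$-tubes whose slopes form a $(\rho,s,\rho^{-\eta})$-set. Then the union of these families contains $\gtrsim M\rho^{-\min(r,(r+s)/2,1)+\eps}$ tubes.
\end{theorem}

\begin{lemma}\label{fur}
Let $0<h\le1$, and let $P=(t,x)\in\R^{1+k}$ and $L=(y,\xi)\in\R^{2k}$ be moderate, with $x=y+t\xi+O^*(\delta^h)$. Suppose that $\xi$ is $s$-spread over $AP_h$, where $0<s\le1$. Here and below, spreading is up to $h$.
\begin{enumerate}
\item[(i)] If $P$ is $r$-spread over $A$, with $s\le r\le1$, then $I(P_h;L_h|A)\ge(r+s)h/2$.
\item[(ii)] If $t$ is $\kappa$-spread over $AL_h$, with $\kappa>0$, then $I(P_h;L_h|A)\ge\min(s+\kappa,1)h$.
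\end{enumerate}
\end{lemma}

\begin{proof}
Work over $A$, and first let $k=1$. We claim that if $P$ is $r$-spread, with $0<r\le2$, then
\begin{equation}\label{planar}
I(P_h;L_h)\ge h\min\big(r,\tfrac{r+s}2,1\big).
\end{equation}
After a translation and a shear with moderate integer coefficients, $t,x,\xi\in[0,1)$. Changing $y$ by $O^*(\delta^h)$ makes the incidence exact. These operations change no entropy.

Fix $\eta>0$ and a finite $\eta$-net of $[0,h]$ containing $0$. By (P2), $(P_h,L_h)$ lies in a definable set $X$ of incident square--tube pairs with the following properties, for each $v$ in the net:
\begin{itemize}
\item at most $\delta^{-H(L_h)-\eta}$ tubes occur;
\item each $\delta^v$-square contains at most $\delta^{-H(P_h)+rv-\eta}$ of the squares;
\item each square has at most $\delta^{-H(L_h|P_h)+sv-\eta}$ tubes with slope in a given $\delta^v$-interval.
\end{itemize}
Also $|X|\ge\delta^{-H(P_hL_h)+\eta}$. Hence at least $\delta^{-H(P_h)+3\eta}$ squares have at least $M=\lceil\delta^{-H(L_h|P_h)+3\eta}\rceil$ tubes. Keep these squares, and $M$ tubes for each. They satisfy the hypotheses of Theorem \ref{RW} with constants $\delta^{-O(\eta)}$. Applying that theorem in the factors of the ultraproduct, and letting $\eta\to0$, gives \eqref{planar}. This proves (i) for $k=1$.

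For (ii), let $u=\inf_{0<v\le h}I(P_v;L_v)/v$. Since $H(L_v)=I(P_v;L_v)+H(L_v|P_v)$, the vector $L$ is $(u+s)$-spread. Write the incidence as $y=x-\xi t+O^*(\delta^h)$, so that $(\xi,y)$ is a point on a line of slope $-t$. Applying \eqref{planar} at each scale $v\le h$ gives
\[
u\ge\min\big(u+s,\tfrac{u+s+\kappa}2,1\big).
\]
Since $s>0$, it follows that $u\ge\min(s+\kappa,1)$.

For general $k$, take $(e_0,e)\in\R^{1+k}$ generic over $P_hL_h$, and consider $(t,e\cdot x)$ and $(e\cdot y,e\cdot\xi)$. Lemma \ref{mar}, applied to $e\cdot\xi$ and to $e_0t+e\cdot x$, shows that these satisfy the planar hypotheses over $e_0e$. Their mutual information is at most $I(P_h;L_h)$.
\end{proof}

\section{An incidence theorem}\label{incsec}

Fix $0<\kappa<1$ and $\sigma>0$. Let $p$ be a variable from which a moderate point $(t,x)\in\R^{1+n}$ is definable. The variable $p$ may carry further information. Let $\ell=(y,\xi)\in\R^{2n}$ be moderate, with $\ell=\ell_1$ and
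\[
x=y+t\xi+O^*(\delta).
\]
A \emph{state} is a pair $(A,a)$, with $0\le a\le1$, such that
\begin{enumerate}
\item[(S1)] $H(t_v|A\ell)\ge\kappa v$ for $0\le v\le1$;
\item[(S2)] $H(\ell_a|A)=0$;
\item[(S3)] $H(\xi_{a+v}|Ap)\ge\sigma v$ for $0\le v\le1-a$.
\end{enumerate}

\begin{theorem}\label{inc}
Let $(A_0,a_0)$ be a state and $\eps>0$. There are $a\in[a_0,1]$ and $A\supset A_0\cup\{\ell_a\}$ such that $\xi$ lies within $O^*(\delta)$ of an $A$-definable line in $\R^n$, and
\[
I(p;\ell|A_0)\ge\kappa(1-a_0)+(1-\kappa)(1-a)+I(\ell;A|A_0p)-\eps .
\]
\end{theorem}

\begin{proof}
We may assume $\eps<\kappa$ and, after decreasing $\sigma$, that $\sigma\le\eps(1-\kappa)/3$. Put
\[
\Delta(A)=I(p;\ell|A)-H(\ell|Ap).
\]
If $\ell$ determines $b$ over $A$, the chain rule gives
\begin{equation}\label{gain}
\Delta(A)-\Delta(Ab)=I(p;b|A)-H(b|Ap)=2I(p;b|A)-H(b|A).
\end{equation}
Adjoining such a $b$ to $A$ preserves (S1). Call a state $(A',a')$ a \emph{successor} of $(A,a)$ if $A'\supset A$, $a'\ge a$ and
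\[
\Delta(A)-\Delta(A')\ge(\kappa-\eps)(a'-a).
\]
This relation is transitive. Two operations always produce a successor with the same $a$:
\begin{itemize}
\item adjoining a tuple $c$ with $I(p\ell;c|A)=0$, by (P5);
\item adjoining \emph{common information}, meaning a variable determined over $A$ by each of $p$ and $\ell$, by \eqref{gain}.
\end{itemize}

Let $\mathcal W(A)$ consist of the differences of copies of $\xi$ over $A$, together with $\delta$ times the standard basis vectors. Define
\[
\nu(A)=\inf\{-\lg|\det(w^1,\dots,w^n)|:w^i\in\mathcal W(A)\}\in[0,n].
\]
Thus $\delta^{\nu(A)}$ is roughly the volume of the smallest box, of width at least $\delta$, to which $A$ confines $\xi$. The quantity $a+\nu(A)$ is bounded, and does not decrease on passing to a successor. Call a state \emph{terminal} if no successor increases it.

The state $(A_0,a_0)$ has a terminal successor. Indeed, let $(A_{i+1},a_{i+1})$ be a successor of $(A_i,a_i)$ that comes within $2^{-i}$ of the supremum of $a+\nu$ over such successors. By (P1) and continuity in the scale, $(\bigcup A_i,\lim a_i)$ is a state and succeeds every $(A_i,a_i)$. It is therefore terminal.

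Fix a terminal successor $(A,a)$. Its successors are also terminal, so we may enlarge $A$ by the two operations above. In particular we assume that $\ell_a$ and its mesh belong to $A$. We will prove:
\begin{equation}\label{goal}
I(p;\ell|A)\ge1-a,\quad\text{and $\xi$ is within $O^*(\delta)$ of an $A$-definable line.}
\end{equation}
Together with $\Delta(A_0)\ge\Delta(A)+(\kappa-\eps)(a-a_0)$, this gives the theorem. Since \eqref{goal} is trivial for $a=1$, assume $a<1$. From now on all entropies and copies are over $A$.

\medskip
\noindent\textbf{Step 1: the directions are $(1-\kappa)$-spread.}
For $0\le v\le1-a$ put $\varphi(v)=H(\xi_{a+v}|p)=H(\ell_{a+v}|p)$, and let $s=\inf_{v>0}\varphi(v)/v\ge\sigma$. Subtract the line $\ell_a$, and divide $x,y,\xi$ by its mesh. Lemma \ref{fur}(ii) then gives
\begin{equation}\label{iso}
I(p;\ell_{a+h})\ge\min(s+\kappa,1)h\qquad(0<h\le1-a).
\end{equation}
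Suppose that $s<1-\kappa$. Let $h$ minimize $\varphi(v)-(s+\eps)v$. Then $h>0$ and $\varphi(h)\le(s+\eps)h$. Moreover $\varphi(v)-\varphi(h)\ge\sigma(v-h)$ for $v\ge h$, so $(A\ell_{a+h},a+h)$ is a state. It is a successor by \eqref{gain} and \eqref{iso}, contradicting terminality. Therefore
\begin{equation}\label{spread}
\varphi(v)\ge(1-\kappa)v\qquad(0\le v\le1-a).
\end{equation}
Now \eqref{iso} gives the first half of \eqref{goal}.

\medskip
\noindent\textbf{Step 2: affine coordinates.}
By saturation, the infimum defining $\nu(A)$ is attained by a matrix $M=(w^1,\dots,w^n)$. By Cramer's rule, $M^{-1}w$ is moderate for all $w\in\mathcal W(A)$. Thus $\|M^{-1}\|=O^*(\delta^{-1})$, while $\|M\|=O^*(\delta^a)$. Multiply $M$ on the right by an orthogonal matrix so that its columns are orthogonal. Their lengths are $\approx\delta^{1-z_i}$, where we may assume
\[
1-a\ge z_1\ge\dots\ge z_m>0=z_{m+1}=\dots=z_n .
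\]
Choose a copy $\xi^\circ$ of $\xi$. By (P5), all these choices can be made independent of $p\ell$, and we adjoin them to $A$. The vector $M^{-1}(\xi-\xi^\circ)$ is moderate. If $m\le1$, this proves \eqref{goal}. We assume $m\ge2$ and derive a contradiction.

We have $M^{-1}y=M^{-1}(x-t\xi^\circ)+O^*(1)$. So the integer part $k$ of $M^{-1}y$ is common information. Adjoin it, and put $y^\circ=Mk$. Let $\xi',y',x'\in\R^m$ be the first $m$ coordinates of
\[
M^{-1}(\xi-\xi^\circ),\qquad M^{-1}(y-y^\circ),\qquad M^{-1}(x-y^\circ-t\xi^\circ).
\]
These are moderate, and $x'=y'+t\xi'$ with error $O^*(\delta^{z_i})$ in coordinate $i$.

Put $\psi(v)=H(\xi'_v|p)$ for $0\le v\le z_m$. Since $\xi'_v$ determines $\xi_{a+v}$, \eqref{spread} gives
\[
s_0:=\liminf_{v\to0}\psi(v)/v\ge1-\kappa .
\]
Terminality has the following consequence.
\begin{quote}
$(*)$ There is no successor $(A',a)$ with a relation $e\cdot\xi'=c+O^*(\delta^v)$, where $e,c$ are $A'$-definable, $|e|\approx1$ and $0<v\le z_m$.
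\end{quote}
Indeed, $M^{-1}\mathcal W(A')$ would consist of moderate vectors within $O^*(\delta^v)$ of a hyperplane. Then $\nu$ would increase by at least $v$.

\medskip
\noindent\textbf{Step 3: slicing shows that $s_0\le1+\eps/2$.}
Suppose not. With $s=1+\eps/2$, choose $0<h\le z_m$ such that $\psi(w)\ge sw$ on $[0,h]$. Let $e\in\R^m$ be generic over $p\ell$, and put
\[
b=(e\cdot y',e\cdot\xi')_h,\qquad c=(e\cdot\xi')_h .
\]
By (S1), $p$ and an independent copy over $eb$ have times at distance $\approx1$. The two points therefore determine $b$ over $e$. Lemma \ref{pair} and \eqref{gain} give $\Delta(Aeb)\le\Delta(Ae)=\Delta(A)$.

To check (S3), let $g=\xi_{a+v}$. Over $ep$, the variables $b$ and $c$ determine each other, and $H(c|ep)\le h$. Lemma \ref{mar} gives
\begin{align*}
H(g|epb)&=H(g|p)+H(c|epg)-H(c|ep)\\
&\ge\min_{0\le w\le h}\big(H(g\,\xi'_w|p)-w\big)\ge(1-1/s)\varphi(v)\ge\sigma v .
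\end{align*}
Here we used $w\le H(g\,\xi'_w|p)/s$, then \eqref{spread} and $1-1/s\ge\eps/3$. Thus $(Aeb,a)$ is a successor, contradicting $(*)$.

\medskip
\noindent\textbf{Step 4: a second line through $p$.}
Let $q$ be an independent copy of $p$ over $\ell$, with coordinates $(t^q,x^q)$. Let $\tilde\ell=(\tilde y,\tilde\xi)$ be a copy of $\ell$ over $p$ with $I(\tilde\ell;q\ell|p)=0$. Both $(q,\ell)$ and $(p,\tilde\ell)$ are copies of $(p,\ell)$. By (S1) and (S3),
\[
|t^q-t|\approx1,\qquad|\xi-\tilde\xi|\approx\delta^a,\qquad\text{and hence}\quad|\xi'-\tilde\xi'|\approx1 .
\]
The three incidences give
\begin{equation}\label{triangle}
x^q-\tilde y-t^q\tilde\xi=(t^q-t)(\xi-\tilde\xi)+O^*(\delta).
\end{equation}
The same identity holds in primed coordinates, with error $O^*(\delta^{z_i})$ in coordinate $i$.

Let $L\subset\R^m$ be the line through $\xi'$ and $\tilde\xi'$. Write it as a graph over a coordinate in which these points differ by $\approx1$, and identify it with its intercept and slope, which are moderate. For $v\le z_m$, \eqref{triangle} shows that $L_v$ is determined by $q$ and $(\tilde y',\tilde\xi')_v$. We claim that
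\begin{equation}\label{claim}
H(\xi'_v|qL_v)\le\eps v\quad\text{for some }0<v\le z_m .
\end{equation}

\emph{Case A: $H(L_v|p)=0$ for some $0<v\le z_m$.}
Choose $L^*$ so that $(q,\ell,L^*)$ is a copy of $(p,\ell,L_v)$. Then $q$ determines $L^*$, and $L^*$ passes within $O^*(\delta^v)$ of $\xi'$. If the slopes of $L$ and $L^*$ differ by $\approx1$, then $L_vL^*$ determines $\xi'_v$, which proves \eqref{claim}.

Otherwise $L-L^*=O^*(\delta^w)$ for some $0<w\le v$. Then each of $p$ and $q$ determines $L_w$, so $H(L_w|\ell)\le I(p;q|\ell)=0$. Thus $L_w$ is common information. Since $m\ge2$, adjoining it contradicts $(*)$.

\emph{Case B: $H(L_v|p)>0$ for all $0<v\le z_m$.}
By Step 3 there is $s\in(0,1]$ with $s<s_0<s+\eps$. Choose $0<h\le z_m$ such that
\[
\psi(v)\ge sv\quad(0\le v\le h),\qquad\psi(h)\le(s+\eps)h .
\]
Let $0<v\le h$. Over $p$, the variables $\ell,\tilde\ell$ are independent and together determine $L_v$. Hence
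\begin{equation}\label{sym}
H(L_v|p\ell)\ge I(\tilde\ell;L_v|p),\qquad H(L_v|p\tilde\ell)\ge I(\ell;L_v|p).
\end{equation}
The right sides are positive. For if $I(\ell;L_v|p)=0$, then $\ell$ and an independent copy over $pL_v$ give two points near $L_v$ at distance $\approx1$. These determine $L_v$, and Lemma \ref{pair} gives $H(L_v|p)=0$, contrary to assumption. The same argument applies to $\tilde\ell$.

Since this holds at every positive scale, $L_v$ and an independent copy over $p\,\xi'_v$ have slopes differing by $\approx1$. They determine $\xi'_v$, so Lemma \ref{pair} gives $I(\ell;L_v|p)\ge\psi(v)/2\ge sv/2$. The same holds for $\tilde\ell$. By \eqref{sym},
\[
\theta:=\inf_{0<v\le h}v^{-1}\min\big(H(L_v|p\ell),H(L_v|p\tilde\ell)\big)\ge s/2 .
\]
If $\theta<s$, apply Lemma \ref{fur}(i) over $p$ to the line $L$ and each of the points $\xi'$, $\tilde\xi'$. Both right sides in \eqref{sym} are then at least $(s+\theta)v/2$. This gives $\theta\ge(s+\theta)/2$, a contradiction. So $\theta\ge s$.

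By independence, $H(L_v|q\ell)\ge H(L_v|pq\ell)=H(L_v|p\ell)\ge sv$. Also $H(\xi'_v|q)=\psi(v)\ge sv$. Lemma \ref{fur}(i), now over $q$, gives $I(\xi'_h;L_h|q)\ge sh$. Since $\psi(h)\le(s+\eps)h$, this proves \eqref{claim}.

\medskip
\noindent\textbf{Step 5: the hairbrush.}
For $0\le v\le1-a$, let $b_v$ be $(y',\xi')$ with the $i$th coordinates rounded at scale $\delta^{\min(v,z_i)}$. It determines $\ell_{a+v}$. Define $\tilde b_v$ in the same way from $\tilde\ell$. Identity \eqref{triangle} shows that
\begin{equation}\label{det}
q\,\tilde b_v\,t_v\text{ determines }b_v,\qquad q\,\tilde b_v\,\xi_{a+v}\text{ determines }t_v .
\end{equation}
Consider the continuous function $j(v)=H(t_v|q\tilde b_v)$. By \eqref{claim} and \eqref{det}, we have $j(v)\le\eps v$ for some $v>0$. Fix the largest $v\le1-a$ with this property.

For $v<w\le1-a$, \eqref{det} gives
\[
\eps w<j(w)\le j(v)+H(\xi_{a+w}|qb_v).
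\]
Thus $H(\xi_{a+w}|pb_v)=H(\xi_{a+w}|qb_v)\ge\sigma(w-v)$, and $(Ab_v,a+v)$ is a state.

Finally, $I(q;\tilde b_v|p)=0$, and $pq$ determines both $b_v$ and $t_v$. Therefore
\begin{align*}
I(p;b_v)=I(pq;\tilde b_v)&\ge I(b_vt_v;\tilde b_v|q)\\
&=H(b_v|q)+H(t_v|qb_v)-j(v)\ge H(b_v|p)+(\kappa-\eps)v .
\end{align*}
The last step uses $H(t_v|qb_v)\ge H(t_v|q\ell)=H(t_v|\ell)\ge\kappa v$. By \eqref{gain}, $(Ab_v,a+v)$ is a successor. This contradicts terminality, so $m\le1$ and \eqref{goal} holds.
\end{proof}

\section{From waves to paths}\label{waves}

In this section all numbers are standard. Let $d=n+1$, and suppose that Theorem \ref{main} fails. Since $0<(2\alpha-n)/3<\min(1,\alpha-1)$, there are $\gamma>0$ and $\kappa$ with
\begin{equation}\label{kappa}
(2\alpha-n)/3<\kappa<\min(1,\alpha-1)
\end{equation}
such that $\int|E_Sf|^2d\mu\ge R^{\kappa+3\gamma}$, with $\|f\|_2=1$, occurs for arbitrarily large $R$.

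Fix a large integer $J$ and put $\eta=J^{-1/2}$. Enlarging $R$ by a factor at most $2$, we may write $R=K^{2J}$, where the integer $K$ is as large as we like in terms of $J$. Constants $C$ and implied constants are independent of $J$ and $K$. We write $X\lessapprox Y$ for $X\le K^{C\eta}Y$.

\subsection*{Normalization}
Divide $S$ into $O(K^{2n})$ pieces whose diameters are a small multiple of $K^{-2}$. Select one by the triangle inequality and rescale it parabolically. The spatial change of variables is a contraction whose inverse has norm $O(K^4)$. After renormalizing $f$ and $\mu$, the total loss is at most $K^C\le R^\gamma$. We may therefore assume that $\int|Ef|^2d\mu\ge R^{\kappa+2\gamma}$, where $\|f\|_2=1$ and
\[
Ef(x,t)=\int_{[-1/2,1/2]^n}e^{i(x\cdot\omega-t\Phi(\omega))}f(\omega)\,d\omega,
\]
with $\Phi(0)=0$, $\nabla\Phi(0)=0$ and $D^2\Phi=\mathrm{Id}+O(K^{-2})$.

A \emph{cap of level $j$}, for $0\le j\le J$, is a cube $\tau$ in the partition of $[-1/2,1/2]^n$ into cubes of side $K^{-j}$. Let $\xi_\tau$ be the value of $\nabla\Phi$ at its centre. The \emph{$\tau$-coordinates} of $(x,t)$ are
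\[
\big(K^{-j}(x-t\xi_\tau),\,K^{-2j}t\big).
\]
Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on the unit ball and spectrum in $B(0,\frac1{10n})$. Put $F_\tau=\chi(\cdot/R)E(f1_\tau)$. In $\tau$-coordinates, after removing a modulation, $F_\tau$ has spectrum in $[-n,n]^{n+1}$.

A \emph{node} is a pair $T=(\tau,z)$, where the $\tau$-coordinates of $z$ lie in $n^{-1}\Z^{n+1}$. Its \emph{amplitude} is $|F_\tau(z)|$, which is $O(1)$. Its \emph{time} is the last coordinate of $z$. The sampling theorem gives
\[
F_\tau=\sum_{T=(\tau,z)}F_\tau(z)\phi_T .
\]
In $\tau$-coordinates, $\phi_T$ is a modulated translate of a fixed Schwartz function with spectrum in $[-2n,2n]^{n+1}$.

We will use the sampling inequality: for a function with bounded spectrum, the $\ell^p$ norm on the lattice is at most a constant times the $L^p$ norm. Since $\|F_\tau\|_2^2\lesssim R\|f1_\tau\|_2^2$, it gives
\begin{equation}\label{bessel}
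K^{nJ}\sum_{(\tau,z)\text{ of level }J}|F_\tau(z)|^2\lesssim1 .
\end{equation}

At level $0$ we have $|F_\tau|^2\lesssim\sum_T|F_\tau(z)|^2|\phi_T|$. The weights $\int|\phi_T|\,d\mu$ sum to $O(r^\alpha)$ over the nodes in any ball of radius $r\ge1$. Nodes outside $B(0,2R)$, and nodes with amplitude or weight below $R^{-d}$, contribute $O(1)$ to the integral. Dyadic pigeonholing gives $R^{-d}\le\lambda_0,\mu_0\lesssim1$ and a set $Y_0$ of level $0$ nodes in $B(0,2R)$, of amplitude at least $\lambda_0$, such that
\begin{equation}\label{start}
\mu_0\lambda_0^2|Y_0|\ge R^{\kappa+\gamma},\qquad\mu_0|Y_0\cap B(z,r)|\lesssim r^\alpha\quad(r\ge1).
\end{equation}

\subsection*{One step}
Fix a cap $\tau$ of level $j<J$, and work in $\tau$-coordinates with the modulation removed. Identify the children of $\tau$ with their rescaled centres $u\in[-1/2,1/2]^n$. If $T$ is a node of the child $u$, then $\phi_T$ has spectrum in
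\begin{equation}\label{slab}
\{(\omega,\zeta):|\omega-u|\lesssim K^{-1},\ |\zeta+|\omega|^2/2|\lesssim K^{-2}\}.
\end{equation}
A \emph{strip} is the $K^{-1}$-neighbourhood of a line in $\R^n$. For a set $\Theta$ of children, let $D(\Theta)$ be the least number of parallel strips that cover it.

\begin{lemma}\label{dec}
If the Schwartz functions $V_u$ have spectra in \eqref{slab}, then
\[
\Big\|\sum_{u\in\Theta}V_u\Big\|_6\lessapprox D(\Theta)^{1/3}\Big(\sum_{u\in\Theta}\|V_u\|_6^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $n=1$, where $D=1$, this is the decoupling theorem for the parabola \cite[Theorem 1.1]{BD}.

In general, rotate so that the strips are parallel to the first axis. Group the $u$ according to the cube $Q$ of a $K^{-1}$-grid in $\R^{n-1}$ containing their last $n-1$ coordinates. This gives $O(D)$ sums $V_Q$, where $D=D(\Theta)$. Choose Fourier multipliers $P_Q$ in those coordinates, translates of a single smooth bump of width $O(K^{-1})$, with $P_QV_Q=V_Q$.

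The map $(h_Q)\mapsto\sum P_Qh_Q$ has norm $O(1)$ from $L^2(\ell^2)$ to $L^2$. It has norm $O(D^{1/2})$ from $L^\infty(\ell^2)$ to $L^\infty$, because all the kernels have the same modulus. Interpolation and Minkowski's inequality give
\[
\Big\|\sum V_Q\Big\|_6\lesssim D^{1/3}\Big(\sum\|V_Q\|_6^2\Big)^{1/2}.
\]
On the spectrum of $V_Q$, the function $\omega_2^2+\dots+\omega_n^2$ is affine up to $O(K^{-2})$. After a shear and a modulation, the case $n=1$ applies to $V_Q$ for each fixed $(x_2,\dots,x_n)$. Integrating in these variables and using Minkowski's inequality completes the proof.
\end{proof}

For a unit vector $e$ and $u\in\Theta$, put
\[
m_e(u)=\#\{u'\in\Theta:\operatorname{dist}(u'-u,\R e)\le10n/K\}.
\]

\begin{lemma}\label{greedy}
Every set of children can be partitioned into $\lessapprox1$ sets $\Theta$ such that, with $N=|\Theta|$ and $D=D(\Theta)$,
\begin{equation}\label{moment}
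\frac1N\sum_{u\in\Theta}\Big(\frac{D\,m_e(u)}N\Big)^\eta\le C\log K\qquad\text{for every }e .
\end{equation}
\end{lemma}

\begin{proof}
Choose a subset $\Theta$ maximizing $|\Theta|D(\Theta)^{-\eta}$. It contains at least a fraction $K^{-n\eta}$ of the given set. For $r\ge1$, the set $\{u:m_e(u)\ge rN/D\}$ is covered by $CD/r$ strips parallel to $e$. To see this, take a maximal $K^{-1}$-separated subset of its projection to $e^\perp$. By maximality of $\Theta$, the set has at most $(C/r)^\eta N$ elements. Summing over dyadic $r\le K^n$ gives \eqref{moment}. Now remove $\Theta$ and repeat. The process ends after $O(K^{n\eta}\log K)$ rounds.
\end{proof}

A \emph{block} is the set of nodes of $\tau$ in one cube of a grid of side $K^2$, in $\tau$-coordinates.

\begin{lemma}\label{step}
Let $Y$ be a subset of a block, with all amplitudes at least $\lambda\ge R^{-3d}$. Then $Y$ can be partitioned into $\lessapprox1$ \emph{groups} $G$. Each group has a set $\Theta$ satisfying \eqref{moment}, dyadic numbers $W\geq1$ and $\lambda'\ge\lambda K^{-n-2}$, and a set $G^+$ of nodes, with the following properties.

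The set $G^+$ consists of between $W$ and $2W$ nodes of each cap in $\Theta$. They have amplitudes in $[\lambda',2\lambda')$, and lie within $K^{2+\eta}$ of the block in $\tau$-coordinates. With $N=|\Theta|$ and $D=D(\Theta)$,
\begin{enumerate}
\item[(a)] $\lambda\lessapprox N\lambda'$;
\item[(b)] $\lambda^2\,\#\{T\in G:T\text{ has time }t\}\lessapprox\lambda'^2NWK^n$ for every $t$;
\item[(c)] $\lambda^6|G|\lessapprox D^2N^3\lambda'^6WK^{n+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $F_\tau$ using the nodes of its children. Discard the nodes farther than $K^{2+\eta}$ from the block, and those of amplitude below $\lambda K^{-n-1}$. For large $K$, they contribute at most $\lambda/2$ on the block.

Sort the remaining nodes by dyadic amplitude $\lambda'$. For each $\lambda'$, sort the caps by the dyadic number $W$ of such nodes they have, and apply Lemma \ref{greedy} to each class. This gives $\lessapprox1$ sets $G^+$, with corresponding partial sums $V=\sum_{u\in\Theta}V_u$. Assign each node of $Y$ to one sum with $|V|\gtrapprox\lambda$ at that node. This defines the groups.

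For the nodes of one cap we have $\sum_T|\phi_T|\lesssim1$. Consequently, in $\tau$-coordinates,
\[
\|V_u\|_\infty\lesssim\lambda',\qquad\|V_u(\cdot,t)\|_2^2\lesssim\lambda'^2WK^n,\qquad\|V_u\|_6^6\lesssim\lambda'^6WK^{n+2}.
\]
Now (a) is the triangle inequality. Orthogonality and the sampling inequality at a fixed time give (b). Lemma \ref{dec} and the sampling inequality give (c).
\end{proof}

\subsection*{Iteration}
We construct sets $Y_j$ of level $j$ nodes with amplitudes at least $\lambda_j$, and retain certain groups in each. A \emph{path of length $j$} is a sequence $(T_0,\dots,T_j)$, with $T_0\in Y_0$, such that for each $i<j$ the node $T_i$ lies in a retained group $G$ and $T_{i+1}\in G^+$.

Given $Y_j$, apply Lemma \ref{step} in every block. The dyadic sizes of $(|G|,N,D,W,\lambda')$ take at most $(\log K)^6$ values. Choose the value $(U_j,N_j,D_j,W_j,\lambda_{j+1})$ whose groups contain the endpoints of the most paths of length $j$. Retain those groups, and let $Y_{j+1}$ be the union of their sets $G^+$. The bound $\lambda_j\ge R^{-3d}$ holds throughout. Each node of $Y_{j+1}$ lies in $G^+$ for $\lessapprox1$ groups $G$.

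Define
\[
M_j=|Y_0|\prod_{i<j}\frac{N_iW_i}{U_i},\qquad\mathcal E_j=M_j\lambda_j^2K^{nj},\qquad\rho_j=\frac{\mathcal E_j}{\mathcal E_{j+1}},\qquad\Gamma_j=\frac{\lambda_j^2}{N_j\lambda_{j+1}^2}.
\]
Here $\mathcal E_j$ measures the energy at level $j$, and $\Gamma_j$ measures constructive interference. By induction, $|Y_j|\le4^jM_j$, and the number of paths of length $j$ lies between $(\log K)^{-6j}$ and $4^j$ times
\begin{equation}\label{paths}
M_0\prod_{i<j}N_iW_i=M_j\prod_{i<j}U_i .
\end{equation}
Parts (a) and (c) of Lemma \ref{step} become
\begin{equation}\label{Gamma}
\Gamma_j\lessapprox N_j,\qquad\Gamma_j\lessapprox D_jK\rho_j^{-1/2}.
\end{equation}
Part (b) says that a retained group has $\lessapprox U_j/\rho_j$ nodes at any one time. Since a block has $O(K^2)$ times, $\rho_j\le K^3$.

At most $R^{C\eta}\prod_{i<J}U_i$ paths end at any node of $Y_J$. Hence $|Y_J|\ge R^{-C\eta}M_J$, and \eqref{bessel} gives $\mathcal E_J\le R^{C\eta}$. Choose $k\in\{0,\dots,J\}$ minimizing $K^{2\kappa k}\mathcal E_k$. By \eqref{start}, for large $J$,
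\begin{equation}\label{extremal}
\frac{\mu_0\mathcal E_0}{\mathcal E_k}\ge R^{\gamma/2}K^{2\kappa k},\qquad\prod_{j=i}^{k-1}\rho_j\ge K^{2\kappa(k-i)}\quad(0\le i\le k).
\end{equation}
The first inequality and $\rho_j\le K^3$ imply $k\ge\gamma J/4$. Put $\delta=K^{-k}$. From now on paths have length $k$, and products are over $0\le j<k$ unless further restricted.

Consecutive nodes of a path are within $O(K^{2+\eta})$ in the coordinates of the earlier cap. Write $T_j=(\tau_j,z_j)$ and $z_j=(x_j,t_j)$. Summing these displacements gives
\begin{equation}\label{move}
|t_j-t_0|\lesssim K^{2j+\eta},\qquad|x_k-x_0-(t_k-t_0)\xi_{\tau_k}|\lesssim K^{k+1+\eta}.
\end{equation}

Fix a $K^{-1}$-net of at most $K^n$ unit vectors. For a path, let $m_j^e$ be $m_e(\tau_{j+1})$, computed in the set $\Theta$ attached to the group of $T_j$. Call the path \emph{good} if
\[
\prod_{j\ge i}\frac{D_jm_j^e}{N_j}\le R^{\sqrt\eta}\qquad\text{for all $i\le k$ and all $e$ in the net.}
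\]
Sum the $\eta$th power of this product over all paths, using \eqref{moment} at each level. The number of paths that are not good is at most
\[
(J+1)K^n(C\log K)^JR^{-\eta^{3/2}}M_0\prod N_jW_j .
\]
Since $R^{\eta^{3/2}}=K^{2J^{1/4}}$, at least half of all paths are good when $J$, and then $K$, are large. Let $\Omega$ be the set of good paths.

\begin{lemma}\label{count}
Let $0\le i\le k$.
\begin{enumerate}
\item[(i)] The number of paths with a given $T_k$, and with $t_0$ in a given interval of length $K^{2i}$, is at most $R^{C\eta}K^{-2\kappa(k-i)}\prod U_j$.
\item[(ii)] The number of good paths with a given $T_0$, and with $\xi_{\tau_k}$ within $\delta$ of a given segment of length $K^{-i}$, is at most $C^kR^{\sqrt\eta}\prod W_j\prod_{j\ge i}(N_j/D_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose the nodes backwards. Given $T_{j+1}$, there are $\lessapprox U_j$ choices of $T_j$. For $j\ge i$, \eqref{move} leaves $\lessapprox1$ possible times, so there are only $\lessapprox U_j/\rho_j$ choices. Now use \eqref{extremal}.

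(ii) Each $\xi_{\tau_{j+1}}$ must lie within $(\sqrt n+1)K^{-j-1}$ of the segment. Call a cap with this property admissible. For $j<i$ there are $O(1)$ admissible caps of level $j+1$.

Let $e$ be a net vector closest to the direction of the segment. Since $D^2\Phi=\mathrm{Id}+O(K^{-2})$, any two admissible children $u,u'$ of one cap satisfy $\operatorname{dist}(u-u',\R e)\le10n/K$. So the sum of $1/m_e(u)$ over the admissible elements of any $\Theta$ is at most $1$. It follows that the sum of $\prod_{j\ge i}1/m_j^e$ over the paths in question is at most $C^k\prod W_j$. The definition of a good path now gives the bound.
\end{proof}

\section{Proof of Theorem \ref{main}}

Carry out Section \ref{waves} for each large $J$, and take the ultraproduct of Section \ref{coarse}. We enumerate $\Omega$ and $Y_k$ by integers, and include in the structure the maps giving the endpoints of a path and the position and direction of a node. Since $k\ge\gamma J/4$, the numbers $K$ and $R^{\sqrt\eta}$ are moderate, and $\lg|\Omega|<\infty$.

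Let $\pi$ be a generic point of $\Omega$. Let $p=z_0$ be its starting point and $T=T_k$ its last node. Let $Q$ be $p$ rounded to the grid $\delta^{-2}\Z^{n+1}$. Put
\[
(x,t)=\delta^2(p-Q),\qquad(x^T,t^T)=\delta^2(z_k-Q),\qquad\ell=(y,\xi)=(x^T-t^T\xi_{\tau_k},\,\xi_{\tau_k})_1 .
\]
By \eqref{move}, these vectors are moderate and $x=y+t\xi+O^*(\delta)$. Each of $p$ and $T$ determines $Q$. Also $T$ and $Q\ell$ determine each other: the directions $\xi_{\tau}$ of level $k$ are $\gtrsim\delta$-separated, and in the rescaled variables the nodes of one cap have spacing $\delta/n$ in space and $1/n$ in time. In the rest of the proof, $t_v$ again denotes rounding.

\medskip
\noindent\emph{The times are spread.}
By \eqref{paths},
\[
H(\pi)=\lg\Big(M_0\prod N_jW_j\Big)=\lg\Big(M_k\prod U_j\Big).
\]
We have $H(p)\le\lg M_0$ and $H(\pi|p)\le\lg\prod N_jW_j$, so both are equalities. We also have $H(T)\le\lg M_k$. Lemma \ref{count}(i), with $i=\lfloor(1-v/2)k\rfloor$, gives $H(\pi|TQt_v)\le\lg\prod U_j-\kappa v$. Therefore
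\begin{equation}\label{time}
H(t_v|Q\ell)=H(t_v|T)\ge\kappa v\qquad(0\le v\le1).
\end{equation}

\noindent\emph{The cost of confining $\xi$ to a segment.}
Suppose that $\xi_a\in A$, and that $\xi$ lies within $O^*(\delta)$ of an $A$-definable line. Let $i=\lfloor ak\rfloor$. By (P4), we may replace $\pi$ by a copy over $pT$ that is independent of $A$ over $pT$. Then $I(T;A|p)=H(\pi|p)-H(\pi|pA)$.

For every $\eps>0$, the vector $\xi_{\tau_k}$ lies in an $A$-definable set covered by $\delta^{-\eps}$ of the neighbourhoods in Lemma \ref{count}(ii). That lemma bounds $H(\pi|pA)$, and we obtain
\begin{equation}\label{cost}
I(T;A|p)\ge\lg\Big(\prod_{j<i}N_j\prod_{j\ge i}D_j\Big).
\end{equation}
Put $g=\lg\prod\Gamma_j$. Use the first bound in \eqref{Gamma} for $j<i$, and the second for $j\ge i$. With \eqref{extremal} and \eqref{cost}, this gives
\begin{equation}\label{interference}
g\le I(T;A|p)+(1-\kappa)(1-a).
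\end{equation}

Taking $a=1$ and $A=T\ell$ in \eqref{cost} gives $H(T|p)\ge\lg\prod N_j$. By definition,
\[
\mathcal E_0/\mathcal E_k=(M_0/M_k)\,\delta^n\prod N_j\Gamma_j .
\]
So the first inequality in \eqref{extremal} yields
\begin{equation}\label{energy}
\begin{aligned}
2\kappa&\le\lg\mu_0+H(p)-H(T)+H(T|p)+g-n\\
&=\lg\mu_0+H(p|T)+g-n .
\end{aligned}
\end{equation}

\noindent\emph{Applying the incidence theorem.}
Fix $\sigma>0$. Let $a_0\in[0,1]$ minimize $H(\xi_v|p)-\sigma v$, and put $A_0=Q\ell_{a_0}$. Then $H(A_0|p)=H(\xi_{a_0}|p)\le\sigma$. The pair $(A_0,a_0)$ is a state: (S1) is \eqref{time}, (S2) is clear, and (S3) follows from the choice of $a_0$.

Apply Theorem \ref{inc} with $\eps=\sigma$. For the resulting $A$ and $a$ we have $I(\ell;A|A_0p)\ge I(T;A|p)-\sigma$. By \eqref{interference},
\begin{equation}\label{info}
I(p;\ell|A_0)\ge\kappa(1-a_0)+g-2\sigma .
\end{equation}
The parameters $A_0$ confine $p$ to a tube of length $O(\delta^{-2})$ and radius $O^*(\delta^{a_0-2})$. Covering it by balls of radius $\delta^{a_0-2}$ and using \eqref{start}, we get
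\begin{equation}\label{mass}
\lg\mu_0+H(p|A_0)\le a_0+\alpha(2-a_0).
\end{equation}
Finally, $H(p|T)=H(p|A_0)-I(p;\ell|A_0)$. Substitute \eqref{info} and \eqref{mass} into \eqref{energy}, and use $\kappa<\alpha-1$:
\[
2\kappa\le2\alpha-n-(\alpha-1)a_0-\kappa(1-a_0)+2\sigma\le2\alpha-n-\kappa+2\sigma .
\]
Letting $\sigma\to0$ gives $3\kappa\le2\alpha-n$. This contradicts \eqref{kappa}, and Theorem \ref{main} is proved. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{decay}]
By duality and Cauchy--Schwarz,
\[
\int_S|\widehat\mu(R\omega)|^2\,d\omega\le\|\mu\|\sup_{\|f\|_2=1}\int|E_Sf(Rz)|^2\,d\mu(z).
\]
Apply Theorem \ref{main} to the image of $c_\alpha(\mu)^{-1}R^\alpha\mu$ under $z\mapsto Rz$. This gives
\[
\beta_d(\alpha,S)\ge\alpha-\frac{2\alpha-d+1}3=\frac{\alpha+d-1}3 .
\]
For $\mathbb P^2$ and $1<\alpha\le2$, this equals Du's upper bound. The other two ranges are the known results recalled in the introduction.
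\end{proof}

\begin{proof}[Proof of Corollary \ref{div}]
Let $n/2<\alpha\le n/2+1$, and let $\mu$ be a measure on a unit ball of $\R^n$ with $c_\alpha(\mu)\le1$. We claim that if $f$ has spectrum in $|\omega|\sim R$, then
\begin{equation}\label{maximal}
\int\sup_{0\le t\le1}|e^{it\Delta}f|^2\,d\mu\lesssim_\eps R^{\frac{2n-\alpha}3+\eps}\|f\|_2^2 .
\end{equation}
Centre the ball at the origin, and linearize the supremum by a Borel function $t(x)$. Put $g=f(\cdot/R)$ and $u=e^{it\Delta}g$. Let $\tilde\mu$ be the image of $R^\alpha\mu$ under $x\mapsto(Rx,R^2t(x))$. Then $\tilde\mu(B(z,r))\le r^\alpha$ for all balls in $\R^{n+1}$.

We localize in time as in Lee \cite{Le}. Let $P$ be a smooth cutoff to frequencies $|\omega|\sim1$ with $Pg=g$. The kernel of $e^{it\Delta}P$ decays rapidly away from $|x|\sim|t|$. So on $B(0,R)\times[jR,(j+1)R]$ we have
\[
u=e^{i(t-jR)\Delta}P\big(1_{B(0,CR)}u(\cdot,jR)\big)+O(R^{-10n}\|g\|_2).
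\]
The same kernel bound and a $TT^*$ argument give $\sum_j\|u(\cdot,jR)\|_{L^2(B(0,CR))}^2\lesssim\|g\|_2^2$. Apply Theorem \ref{main} on each of the $O(R)$ cylinders and sum. This gives $\int|u|^2d\tilde\mu\lesssim R^{(2\alpha-n)/3+\eps}\|g\|_2^2$. Since $\|g\|_2^2=R^n\|f\|_2^2$, \eqref{maximal} follows.

Now let $f\in H^s$, and choose $\alpha$ with $2n-6s<\alpha\le n/2+1$. Write $f=\sum_{k\ge0}f_k$ using sharp frequency cutoffs to the dyadic cubes. The piece $f_0$ is controlled by Cauchy--Schwarz. By \eqref{maximal},
\[
\sum_k\sup_{0\le t\le1}|e^{it\Delta}f_k(x)|<\infty
\]
for $\mu$-almost every $x$, for each $\mu$ as above. By Frostman's lemma, this holds outside a set of dimension at most $\alpha$. Where it holds, the series for $e^{it\Delta}f(x)$ converges uniformly on $[0,1]$ and is continuous at $t=0$. Hence $\mathfrak a_n(s)\le2n-6s$. For $n=2$, the matching lower bound is \cite[Theorem 1]{LP}.
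\end{proof}

\end{document}
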